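\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\Order}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\Ex}{\mathrm{E}}
\newcommand{\boxes}{\mathrm{box}}
\newcommand{\PP}{\mathcal{P}}

\title{CRAM in Attractor Space:\\ Editable Strings in $\Order(\gamma)$ Words}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We give a compressed random access memory whose size is proportional to
$\gamma$, the size of a smallest string attractor of its current contents.
Up to a constant factor, $\gamma$ is at most the size of the LZ77 parse, of
the smallest grammar, and of the run-length Burrows--Wheeler transform.
For every fixed $\epsilon>0$, a string of length at most $n$ is maintained in
$\Order(\gamma)+\mathrm{polylog}\,n$ words, \emph{working space included}.
Replacements, insertions, deletions and block copies take polylogarithmic
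worst-case time, and random access takes $\Order(n^\epsilon)$ worst-case time,
all with high probability.
The leading term of the space is optimal as a function of $\gamma$, and
earlier structures with fast updates can exceed it by a logarithmic factor.
Access also becomes polylogarithmic if the queries come in batches of
size~$\gamma$, or if the space is raised by a factor of $\log n/\log\log n$.
The proof uses a relaxation of attractors that is stable under edits, and an
encoding that can be rebuilt in time nearly linear, and space linear, in its
own size.
\end{abstract}

\section{Introduction}

Genome collections and version histories are large mainly because they repeat
themselves, and they keep changing.
One would like to hold such data in a memory that is as small as a compressed
file but can still be read and written.
Jansson, Sadakane and Sung~\cite{JSS} called this a \emph{compressed random
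access memory} (CRAM).
We consider a string $T$ over $[\sigma]$ under the following operations, the
last of which is an addition to their list.
\begin{itemize}
\item[$\bullet$] \texttt{access}: report the letter at a given position.
\item[$\bullet$] \texttt{replace}, \texttt{insert}, \texttt{delete}: change,
add or remove one letter.
\item[$\bullet$] \texttt{copy}: insert a copy of any substring of $T$ at a
given position.
\end{itemize}
All but the first are called \emph{updates}.

\medskip\noindent\textbf{Entropy-compressed memory:}
The structures of~\cite{JSS} occupy $nH_k(T)+o(n\log\sigma)$ bits for
sufficiently small $k$, where $H_k$ is the $k$-th order empirical entropy.
Their time and redundancy have since been improved, in~\cite{GRRV} for
general $k$ and in~\cite{BHKLZ,LLYZ} for $k=0$.
However, $H_k$ does not see long repeats: a thousand copies of a genome cost
about a thousand times as much as one.

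\medskip\noindent\textbf{Read-only memory for repetitive strings:}
An \emph{attractor} of $T$ is a set of positions such that every substring has
an occurrence containing one of them.
Kempa and Prezza~\cite{KP} showed that the minimum size $\gamma$ of an
attractor is, up to a constant factor, a lower bound for the standard
dictionary compressors.
These include LZ77 (with $z$ phrases), the run-length Burrows--Wheeler
transform (with $r$ runs), grammars and macro schemes.
They supported \texttt{access} in $\Order(\gamma\log(n/\gamma))$ words.
Kociumaka, Navarro and Prezza~\cite{KNP} reduced this to
$S_\delta=\Order(\delta\log\frac{n\log\sigma}{\delta\log n})$ words, where
$\delta\le\gamma$ is the substring complexity.
Their bound can still be $\Theta(\gamma\log n)$, and \cite{KNP,Nav} leave open
whether $\Order(\gamma)$ words suffice even when no operation is required.
Shibata and Fujie~\cite{SF} trade size against height in LZ-like encodings,
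which yields a static space--time trade-off relative to $z$.
Access in $n^{o(1)}$ time within $\Order(z)$ or $\Order(r)$ words is a
well-known open problem~\cite{BG,DK}.

\medskip\noindent\textbf{Dynamic memory for repetitive strings:}
Nishimoto and Tabei~\cite{NT} recently reached $S_\delta$ words in expectation,
with $\Order(\log^3n)$ expected amortized time per edit.
Their structure also supports pattern matching.
They survey the earlier ones, among them an $\Order(r)$-word index whose update
time grows with the length of the longest repeat.

\subsection{Our contributions}

We use a word RAM with $\Theta(\log n)$-bit words, where $n$ is a sufficiently
large upper bound on $|T|$ and $\sigma\le n^{\Order(1)}$.
The notation $\tO$ hides factors polylogarithmic in $n$; we do not optimize
their exponents.
``With high probability'' means with probability $1-n^{-C}$ for any desired
constant $C$.
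For a parameter $2\le\tau\le n$, let
\[
\Lambda(x)=x\,\bigl(1+\log_\tau(n/x)\bigr).
\]
Note that $\Lambda(x)=\Order(\Lambda(y))$ whenever $x=\Order(y)$ and
$x,y\le n$.

\begin{theorem}\label{th:main}
A nonempty string $T$, initially one letter long, can be maintained under
$n^{\Order(1)}$ adaptively chosen operations so that, with high probability,
all answers are correct and the following hold.
\begin{enumerate}
\item At every moment, also during operations, the memory in use is
$\Order(\Lambda(\gamma))+\tO(1)$ words, where $\gamma$ refers to the
current $T$.
\item Every update takes $\tO(1)$ time.
\item Every \texttt{access} takes $\tO(\tau)$ time, and $s$ accesses given
together take $\tO(s+\gamma)$ time.
\end{enumerate}
\end{theorem}

The algorithm is not given an attractor or the value of $\gamma$.
Taking $\tau=n^{\epsilon/2}$ gives:

\begin{corollary}\label{cor:main}
For every fixed $\epsilon>0$, updates in $\tO(1)$ time and \texttt{access} in
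$\Order(n^\epsilon)$ time are possible in $\Order(\gamma)+\tO(1)$ words, and
hence in $\Order(\min\{z,r\})+\tO(1)$ words.
\end{corollary}

A binary string with $x$ ones has $\gamma\le x+1$, so by counting,
$\Omega(\gamma)$ words are necessary whenever $\gamma\le n^{1-\Omega(1)}$.
The proof also shows that a text can be loaded letter by letter in $\tO(|T|)$
time, or from its LZ77 parse in $\tO(z)$ time, without ever exceeding the space
bound of the final text.
Table~\ref{tbl} compares the results.

\begin{table}[tb]
\caption{Earlier and new bounds. Additive $\tO(1)$ terms in the space are
omitted. The space in the last row is incomparable with $S_\delta$.}\label{tbl}
\centering\small
\begin{tabular}{l@{\quad}l@{\quad}l@{\quad}l}
Space & \texttt{access} & Update & Ref.\\\hline
$nH_k+o(n\log\sigma)$ bits & $\Order(\frac{\log n}{\log\log n})$ &
 $\Order(\frac{\log n}{\log\log n})$ & \cite{GRRV,JSS}\\
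$S_\delta$ words & $\tO(1)$ & none & \cite{KNP}\\
$S_\delta$ words, expected & $\tO(1)$ & $\tO(1)$ amortized & \cite{NT}\\
$\Order(\gamma)$ words & $\Order(n^\epsilon)$ & $\tO(1)$ & New\\
$\Order(\gamma+\gamma\frac{\log(n/\gamma)}{\log\log n})$ words & $\tO(1)$ &
 $\tO(1)$ & New\\\hline
\end{tabular}
\end{table}

Like~\cite{JSS}, we work in phases and postpone re-encoding.
Three obstacles arise.
First, postponing needs a measure that changes slowly, and a single edit can
nearly double $\gamma$~\cite{AFI}.
We replace $\gamma$ by a measure $\kappa\le\gamma$ that changes by at most~3.
Second, a hierarchical parse has $\Order(\kappa)$ symbols on each of
$\Order(\log n)$ levels, so we can afford only $\Order(1)$ bits per symbol.
We describe each level by a permutation and prove that these permutations are
highly clustered.
Third, re-encoding must read a representation that is too slow to query and
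would be too large if unpacked.
We regenerate its levels one at a time and serve many queries from each.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects basic tools, and Section~\ref{sec:cover}
introduces $\kappa$.
The parse is defined in Section~\ref{sec:parse} and turned into a read-only
structure in Section~\ref{sec:static}.
Section~\ref{sec:dynamic} adds updates and proves Theorem~\ref{th:main}.
Open questions are in Section~\ref{sec:end}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Strings and bit vectors}

We write $S(a,b]$ for $S[a+1..b]$.
Outside $[1,|S|]$, every string is \emph{padded} with a special letter $\#$.
\emph{Colex} order is the lexicographic (lex) order of the reversed strings.
Karp--Rabin fingerprints~\cite{KR} of $\Order(\log n)$ bits distinguish, with
high probability, all distinct strings of equal length in a fixed family of
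$n^{\Order(1)}$ strings of length $\Order(n)$.
Given lengths, they can be combined in $\tO(1)$ time under concatenation,
powers and removal of a prefix.
A bit vector supports rank and select in $\tO(1)$ time, with constant-factor
overhead, if we store a count after every $\log n$ bits.

\subsection{Clustered permutations}

View a permutation $g$ of $N\le n$ elements as the set of points $(i,g(i))$.
A \emph{$t$-box} is a product of two intervals of at most $t$ integers.
Let $\boxes_t(g)$ be the least number of $t$-boxes covering the points, and put
$Q(g)=\sum_{i=0}^{\lceil\log N\rceil}\boxes_{2^i}(g)$.
The next lemma uses doubly exponential cell sizes, an idea that also appears
in~\cite{PSZ}.

\begin{lemma}\label{lem:perm}
One can store $g$ in $\Order(Q(g))$ bits and evaluate it in $\tO(1)$ time.
\end{lemma}

\begin{proof}
Take levels $j=0,1,2,4,\dots$ until $2^j\ge N$.
On level $j$, cut the plane into aligned cells of side $2^j$.
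At most $4\boxes_{2^j}(g)$ cells are nonempty, and at most $2^j$ of these lie
in one row of cells.
List them row by row, marking the start of each row in a bit vector.
Below the last level, a cell stores the index of its parent within the
parent's row, and those bits of its column number that the parent does not
determine.
This is $\Order(j+1)$ bits.
To find $g(i)$, start at the only cell of row $i$ on level~0 and collect the
column bits on the way up.
Since $\boxes_t$ is nonincreasing in $t$, level $j\ge1$ costs
$\Order(\sum_{j/2<i\le j}\boxes_{2^i}(g))$ bits, and level~0 costs $\Order(N)$.
\qed
\end{proof}

Here and below, the $\tO(1)$ words that hold addresses of arrays are not
counted; they go into the additive term of Theorem~\ref{th:main}.

\section{Covers of similar strings}\label{sec:cover}

A \emph{pointer} is a position $p$ in some string $S_p$ over $[\sigma]$, not
necessarily in $T$.
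A set of pointers \emph{covers} $T$ if every nonempty substring of $T$ has, for
some pointer $p$, an occurrence in $S_p$ that contains $p$.
Let $\kappa(T)$ be the minimum size of a cover.
An attractor is a cover, so $\kappa(T)\le\gamma(T)$.

\begin{theorem}\label{th:stable}
If $T'$ is a substring of $T$, then $\kappa(T')\le\kappa(T)$.
If $T'$ arises from $T$ by one update, then $|\kappa(T')-\kappa(T)|\le3$.
\end{theorem}

\begin{proof}
The first claim is immediate.
After an update, $T'$ is a concatenation of at most three parts, each a letter
or a substring of $T$.
Add to a cover of $T$ the last position in $T'$ of each part.
A substring of $T'$ that avoids these positions is a substring of $T$, so
$\kappa(T')\le\kappa(T)+3$.
The same argument applies with $T$ and $T'$ exchanged.
\qed
\end{proof}

For the analysis in the next two sections, fix $T$ and a cover of size
$\kappa=\kappa(T)$.
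Truncating each $S_p$ around $p$, we may assume $|S_p|\le2n$.
Let $\PP$ consist of this cover and the first and last positions of $T$.
Then $\PP$ covers every substring of the padded $T$ that contains a letter
other than $\#$.

\section{Parsing with contexts}\label{sec:parse}

We adapt restricted recompression~\cite{Jez,KNP,KRRW}, letting the phrases
overlap as in prefix-free parsing~\cite{PFP}.
The parse runs in \emph{rounds} of six \emph{steps}, of types right, left, run,
right, left, pair.
\emph{Stage} $k$ is the state after $k$ steps.
Let $\ell_k=\lceil(8/7)^{\lceil k/6\rceil}\rceil$, and let $K=\Order(\log n)$
be the least multiple of 6 with $\ell_K\ge n$.

At stage $k$ there are two radii $\alpha_k,\beta_k$, and every string $S$ has a
set of \emph{anchors} in $\{0,\dots,|S|\}$.
The \emph{context} of an integer $a$ is $S(a-\alpha_k,a+\beta_k]$.
The context of an anchor is a \emph{vertex}.
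For neighboring anchors $a<a'$, the string $S(a-\alpha_k,a'+\beta_k]$ is an
\emph{edge}.
Its \emph{block} is $S(a,a']$, and its \emph{source} and \emph{target} are the
vertices at $a$ and $a'$.
At stage 0, both radii are 1 and all of $0,\dots,|S|$ are anchors.
Step $k$ acts as follows, with the same random choices for all strings.
\begin{itemize}
\item[$\bullet$] A \emph{right} (\emph{left}) step increases $\beta$
($\alpha$) by a uniformly random integer in $(\ell_k,2\ell_k]$.
\item[$\bullet$] A \emph{run} step drops an anchor if its left neighbor is at
distance $q\le\ell_k$ and its vertex has period $q$.
\item[$\bullet$] A \emph{pair} step colors the vertices of stage $k-3$ with
pairwise independent uniform bits.
It drops an anchor if it has neighbors within distance $\ell_k$ on both sides,
its color is 1, and the color of its left neighbor is 0.
\end{itemize}
There is a constant $c\ge1$ with $\alpha_k,\beta_k\le c\ell_k$ for all $k$.

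\begin{lemma}\label{lem:local}
\textup{(a)} Whether $a$ is an anchor of $S$ depends only on its context.

\noindent\textup{(b)} In a run step, a maximal sequence of dropped anchors has
the form $a,a+q,\dots,a+mq$, with neighbors $a-q$ and $a+(m+1)q$.
Its members have the same vertex.
The union $H$ of their contexts has period $q$, and loses it when extended by
$q$ letters on either side.

\noindent\textup{(c)} A pair step drops no two neighbors.
Given the earlier steps, it drops each anchor with two neighbors within
distance $\ell_k$ with probability $1/4$.
\end{lemma}

\begin{proof}
(a) This holds at stage 0 and is preserved when a radius grows.
Before a run or pair step $k$, the anchors are those of stage $k-3$, and both
radii have since grown by more than $\ell_k$.
So the context of $a$ determines the anchors within distance $\ell_k$ and their
stage-$(k-3)$ vertices.

(b) Let $a$ be dropped, with left neighbor $a-q$.
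By periodicity, each integer in $(a,a+q]$ has the same stage-$(k-3)$ context as
the one $q$ before it.
Hence the right neighbor is $a+q$.
Two neighboring dropped anchors therefore have the same $q$.
Their contexts overlap in at least $q$ letters, so the union has period $q$.
Conversely, if the union of the contexts of $a$ and $a\pm q$ has period $q$,
these contexts are equal, and $a\pm q$ is dropped by (a).

(c) The first claim is clear.
For the second, suppose that after the run step two neighbors at distance
$d\le\ell_k$ have equal vertices.
The edge between them then has period $d$.
If they were neighbors before the run step, the right one would have been
dropped.
Otherwise, by (b), their block is a power of a string of length $q$.
The whole edge then has period $q$, contrary to (b).
So the two colors in question are independent.
\qed
\end{proof}

The integers $0$ and $|S|$ remain anchors throughout.
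Step $k$ merges only blocks of length at most $\ell_k$, so every block of stage
$k$ has length at most $2\ell_k$ or a period at most $\ell_k$.
By (a), every occurrence of an edge, in any string, lies between two
neighboring anchors in the way just defined.
In particular, no edge is a proper prefix or suffix of another of the same
stage.

Call an edge of stage $k$ \emph{new} if step $k$ extended it or formed it by
merging.
We write a new edge as $\lambda H\rho$ and call $H$ its \emph{hub}:
\begin{itemize}
\item[$\bullet$] In a right step, $\lambda H$ is the old edge and $H$ its
target. In a left step, $H\rho$ is the old edge and $H$ its source.
\item[$\bullet$] In a pair step, $H$ is the dropped vertex, so $\lambda H$ and
$H\rho$ are the old edges.
\item[$\bullet$] In a run step, $H$ is as in Lemma~\ref{lem:local}(b), and
$|\lambda|=|\rho|=q$.
\end{itemize}
The \emph{exponent} of a new edge is the number $m$ of
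Lemma~\ref{lem:local}(b) in a run step, and 0 otherwise.
The \emph{hub vertex} is the stage-$(k-1)$ vertex with which $H$ begins and
ends; together with $m$ it determines $H$.
For a fixed hub, the possible $\lambda$ form a suffix-free set and the possible
$\rho$ a prefix-free set.

\begin{lemma}\label{lem:align}
Let $\lambda H\rho$ be a new edge, $u$ a suffix of $\lambda$, and $v$ a prefix
of $\rho$.
Every occurrence of $uHv$ in any string lies inside an occurrence of a new edge
$\lambda'H'\rho'$ of the same stage.
Outside run steps, $H'$ is the given occurrence of $H$.
In a run step, $H'$ has the same hub vertex as $H$.
It ends where $H$ ends if $Hv$ lacks period $q$, and it starts where $H$ starts
if $uH$ lacks period $q$.
\end{lemma}

\begin{proof}
Outside run steps, $H$ marks an anchor of stage $k-1$, which is dropped if the
step is a pair step.
Suppose $\lambda H$ is an old edge.
The letter before the anchor is then not $\#$, so some old edge ends with this
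occurrence of $H$.
That edge is not a proper suffix of $\lambda H$, so it contains $uH$.
If instead $\lambda$ is an extension, then $|\lambda'|=|\lambda|$.
The right side is symmetric.

In a run step, the occurrence of $H$ marks $m+1$ consecutive dropped anchors.
So it lies inside a hub $H'$, and $|u|,|v|\le q$ gives the containment.
If $H'$ continues beyond $H$ on some side, it does so for at least $q$ letters
with period $q$.
\qed
\end{proof}

\begin{lemma}\label{lem:density}
For a fixed string and interval $I$, the number $X_k$ of stage-$k$ anchors in
$I$ satisfies $(\Ex X_k^2)^{1/2}=\Order(1+|I|/\ell_k)$.
\end{lemma}

\begin{proof}
In a pair step $k$, at most $2|I|/\ell_k+2$ anchors of $I$ lack a neighbor
within distance $\ell_k$ on some side.
Let $Y$ of the others survive.
Given the earlier steps, $\Ex Y^2\le X_{k-1}\Ex Y\le\frac34X_{k-1}^2$.
Thus
\[
(\Ex X_k^2)^{1/2}\le\sqrt{3/4}\;(\Ex X_{k-6}^2)^{1/2}+2|I|/\ell_k+2 .
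\]
Induction finishes the proof, since $\sqrt{3/4}\cdot\frac87<1$.
\qed
\end{proof}

Let $N_k$ be the number of distinct stage-$k$ edges of $T$, and $\nu_{k,p}$ the
number of stage-$k$ edge occurrences in $S_p$ that contain $p$.
By the covering property and Lemma~\ref{lem:density},
\begin{equation}\label{eq:N}
N_k\le\sum_{p\in\PP}\nu_{k,p},\qquad \Ex\,\nu_{k,p}^2=\Order(1),\qquad
\Ex N_k=\Order(\min\{\kappa,n/\ell_k\}).
\end{equation}
For rebuilding, we also need the stages with few edges to be close together.

\begin{lemma}\label{lem:light}
There is $J=\Order(\log\log n)$ such that, with probability at least $0.9$,
among any $J$ consecutive rounds one ends with $N_k=\Order(\kappa)$.
\end{lemma}

\begin{proof}
Let $\Phi_i=\sum_p\sum_a(1+(7/8)^i|a-p|)^{-2}$, where $a$ ranges over the
stage-$6i$ anchors of $S_p$.
Then $N_{6i}=\Order(\kappa+\Phi_i)$.
In one round a term grows by a factor of at most $(8/7)^2$.
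The anchors that lack a close neighbor in the pair step form two
$\ell_k$-separated sets, so they contribute $\Order(1)$ per pointer.
Each other anchor survives with probability at most $3/4$.
Hence, for a constant $c_1$ with $\Phi_0\le c_1\kappa$,
\[
\Ex[\Phi_{i+1}\mid\mbox{the first $i$ rounds}]\le\tfrac{48}{49}\Phi_i+c_1\kappa .
\]
So $\Ex\Phi_i\le49c_1\kappa$, and the right side is at most $0.99\Phi_i$
whenever $\Phi_i>100c_1\kappa$.
The probability that $\Phi$ exceeds $100c_1\kappa$ in $J$ given consecutive
rounds is therefore at most $0.99^{J-1}$.
Take a union bound over the rounds.
\qed
\end{proof}

\section{A read-only data structure}\label{sec:static}

\subsection{The skeleton}

Order the vertices of stage 0 lexicographically.
A right (left) step refines the order by the added letters in lex (colex)
order, and the other steps keep it.
The \emph{out-list} of a stage holds the distinct edges of $T$, sorted by
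source and then in lex order.
The \emph{in-list} holds them sorted by target and then in colex order.
We name an edge by its \emph{out-rank}; its position in the in-list is its
\emph{in-rank}.

The new stage-$k$ edges $\lambda H\rho$ of $T$ are also put in two further
lists:
\begin{itemize}
\item[$\bullet$] $L_k$ is sorted by hub vertex, then $\lambda$ (colex), then
$H\rho$ (lex).
\item[$\bullet$] $R_k$ is sorted by hub vertex, then $\rho$ (lex), then
$\lambda H$ (colex).
\end{itemize}
Let $g_k$ be the permutation that maps ranks in $L_k$ to ranks in $R_k$.

The block of a stage-$k$ edge consists of one or more blocks of stage $k-1$.
Call the old edges of the first and last of these its \emph{parts} $x$ and $y$.
Since old edges are prefix-free and suffix-free, the definitions give the
following.
\begin{enumerate}
\item In a left step, the out-list equals $L_k$.
In any other step, it is sorted by the out-rank of $x$ and then in lex order,
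whereas $L_k$ is sorted by the in-rank of $x$ and then in lex order.
\item In a right step, the in-list equals $R_k$.
In any other step, it is sorted by the in-rank of $y$ and then in colex order,
whereas $R_k$ is sorted by the out-rank of $y$ and then in colex order.
\item In a run or pair step, the edges with a given $x$ (or $y$) are either all
new, or consist of that old edge alone.
\end{enumerate}

For every step, the \emph{skeleton} stores $g_k$ by Lemma~\ref{lem:perm}.
It stores the sizes of the groups with equal $x$ or $y$ in items 1 and 2, in
unary and including empty groups, in $\Order(N_{k-1}+N_k)$ bits.
It stores the exponents in the order of $L_k$, in $\Order(\log(m+2))$ bits
each, with a bit vector marking their starts.
Finally, it stores the in-rank and block letter of every stage-0 edge, and the
\emph{top list} of the names of the stage-$K$ edges along $T$.

\subsection{Algorithm for \texttt{access}}\label{sec:access}

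To \emph{evaluate} a stage-$k$ edge means to compute, from its name, its
in-rank, its block length, its exponent, and the names of its parts.
For a new edge we proceed as follows.
\begin{enumerate}
\item Find its rank in $L_k$. In a left step this is the name itself.
Otherwise a unary vector gives the name of $x$ and the offset within its group.
Evaluate $x$, and use its in-rank to locate the same group in $L_k$.
\item Read the exponent and apply $g_k$ to get the rank in $R_k$.
\item Pass from $R_k$ to the in-list in the same way, evaluating $y$.
\end{enumerate}
An edge that is not new is recognized by an empty group in $L_k$, and the
in-rank of $x$ locates it in the in-list.
The block is that of $x$, or that of $x$ followed by that of $y$ after a pair
merge, or the $(m+2)$-th power of that of $x$ after a run merge.
This gives its length and, if desired, its fingerprint.

The \emph{table} of a stage lists the in-rank and block length of each of its
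edges, in $\Order(N_k)$ words.
An evaluation makes at most two recursive calls, so given the table of stage
$k'<k$ it takes $\tO(2^{k-k'})$ time.
The \emph{read-only structure} consists of the skeleton and the table of every
$\lceil\log\tau\rceil$-th stage.

For \texttt{access}, find the position in the top list.
Then descend through the stages, moving to the part that contains the position.
In a run, reduce the offset modulo $q$ and move to $x$.
If the top list has length $\tO(1)$, this takes $\tO(\tau)$ time.

Given a number $B$, call stage $k$ \emph{light} if $6\mid k$ and $N_k\le B$.
The structure \emph{has budget $B$} if it occupies at most $B$ words, its top
list has length at most $\log n$, stage 0 is light, and among any $J$
consecutive rounds one ends in a light stage.

\begin{theorem}\label{th:static}
There is a constant $c_2$ such that, for $B\ge c_2\Lambda(\kappa)$, the
read-only structure has budget $B$ with probability at least $3/4$.
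\end{theorem}

\subsection{Space analysis}

We give every string a weight, which measures how often it appears near
pointers.
Scattered points of $g_k$ will force a sharp fall in weight next to some
pointer.
Over all steps, each pointer can account for only $\Order(\log n)$ halvings on
average.

\medskip\noindent\textbf{Weights.}
An interval of a padded string is \emph{$j$-simple} if it splits into a head, a
body and a tail, possibly empty, as follows.
The head and tail have length at most $(c+2)\ell_j$, and the body has no $\#$
and has a period at most $\ell_j$.
Stage-$j$ edge occurrences are $j$-simple, and so are subintervals of
$j$-simple intervals.
Let $D_{j,p}$ be the union of the $j$-simple intervals of $S_p$ that contain
$p$.
Define
\[
w_k(X)=\sum_{j=k}^{K}2^{k-j}\,\bigl|\{p\in\PP: X\mbox{ occurs in }D_{j,p}\}\bigr|,
\qquad \psi_k(X)=k-\log w_k(X).
\]
These functions do not depend on the random choices.
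The value $\psi_k(X)$ does not decrease when $k$ grows or $X$ is extended.
It is at least $-\log(2|\PP|)$, and at most $k$ if $X$ occurs in some
$D_{k,p}$.

The interval $D_{j,p}$ consists of two $j$-simple intervals meeting at $p$.
Its \emph{core} comprises $p$, the two heads, the two tails, and the first
$\ell_j$ positions of each body.
An occurrence in $D_{j,p}$ that misses the core lies in a body, and can be
shifted left by periods until it meets the core.
Let $n_{k,j,p}$ count the stage-$k$ edge occurrences that meet this core, and
put $W_k=\sum_{j\ge k}2^{k-j}\sum_pn_{k,j,p}$.
Lemma~\ref{lem:density} gives $\Ex\,n_{k,j,p}=\Order(\ell_j/\ell_k)$, so
$\Ex W_k=\Order(\kappa)$.

\medskip\noindent\textbf{Charges.}
Consider an occurrence in $S_p$ of a new stage-$k$ edge $\lambda H\rho$ that
contains $p$.
It need not be an edge of $T$.
Its \emph{charge} to $p$ is
\begin{itemize}
\item[$\bullet$] $\psi_k(u'H\rho)-\psi_k(u'H)$ if $p$ lies in $\lambda$, where
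$u'$ is the part of $\lambda$ after $p$;
\item[$\bullet$] $\psi_k(\lambda Hv')-\psi_k(Hv')$ if $p$ lies in $\rho$, where
$v'$ is the part of $\rho$ before $p$;
\item[$\bullet$] $\psi_k(X)-\psi_k(H)$ if $p$ lies in $H$, where $X=\lambda H$
in a left step and $X=H\rho$ otherwise.
\end{itemize}
Let $C_k$ be the sum of all charges in step $k$.
Let $Z_k$ be the sum of $\log(m+2)$ over the new stage-$k$ edges of $T$.

\begin{lemma}\label{lem:boxes}
$Q(g_k)=\Order(W_k+C_k+Z_k+\sum_p\nu_{k,p}^2)$.
\end{lemma}

\begin{proof}
Let $g_k$ have $N$ points.
Fix a power of two $t\le N$ and put $M=t^{1/8}$.
Call a new edge of $T$ \emph{regular} if its exponent is less than $M$ and it
has an occurrence containing a pointer $p$ with $\nu_{k,p}\le M$.
With $w=Mw_k$, at most $w(X)$ regular edges contain any given string $X$.

Fix $m<M$.
Let $g'$ be the permutation induced by the regular edges of exponent $m$,
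ranked among themselves.
Let $C(m,t)$ be the number of charges in step $k$ that exceed $\frac12\log t$
and come from occurrences of exponent $m$.
We claim that
\begin{equation}\label{eq:claim}
\boxes_t(g')\le C(m,t)+\Order\bigl((N+MW_k)/\sqrt t\bigr).
\end{equation}

\emph{Classes.}
The edges with a given hub occupy the same range of ranks in both lists.
Hubs with at most $t$ edges thus give points within distance $t$ of the
diagonal, which $\Order(N/t)$ boxes cover.
Every other hub $H$ has $w(H)>t$.
For an edge $\lambda H\rho$ with such a hub, let $u$ be the shortest suffix of
$\lambda$ with $w(uH)\le t$, or $u=\lambda$ if there is none.
Define the prefix $v$ of $\rho$ symmetrically.
For fixed $H$, the strings $u$ form a suffix-free set and the strings $v$ a
prefix-free set.
The \emph{class} of the edge is $(u,H,v)$.

Each class fits in one $t$-box.
Indeed, if $w(uH)\le t$, the edges whose $\lambda$ ends with $u$ occupy at most
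$t$ consecutive $L$-ranks.
Otherwise all edges of the class have $\lambda=u$, and they are consecutive in
$L$.
There are at most $t$ of them if $w(Hv)\le t$, and only one if not.
The $R$-ranks are symmetric.

In a run step, we set aside the classes in which $uH$ has period $q$.
Each hub has at most one such $u$.
It differs from $\lambda$ by Lemma~\ref{lem:local}(b), so $w(uH)\le t$.
If the hub has $N_H>t$ edges, these points lie in a $t\times N_H$ rectangle.
So $\Order(N/t)$ boxes cover them for all hubs.
We do the same when $Hv$ has period $q$.

\emph{Witnesses.}
For each remaining class, take an occurrence of $uHv$ that contains a pointer
$p$.
By Lemma~\ref{lem:align}, it lies in an occurrence of a new edge whose hub is
exactly this $H$.
That edge occurrence determines $u$ and $v$, so distinct classes receive
distinct charges.
At most $C(m,t)$ classes have a charge above $\frac12\log t$, and we give each
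its own box.

Consider a class with charge at most $\frac12\log t$.
By the definition of the charge, either some proper, possibly empty, suffix
$u'$ of $u$ satisfies
\begin{equation}\label{eq:popular}
w(u'Hv)\ge w(u'H)/\sqrt t,
\end{equation}
or the mirror statement holds for a proper prefix of $v$.
We treat the first case; the second is symmetric.
Choose the shortest $u'$ satisfying~\eqref{eq:popular}.
As it is a proper suffix of $u$, we have $w(u'H)>t$.

The edges with hub $H$ whose $\lambda$ ends with $u'$ and whose $\rho$ begins
with $v$ include the whole class.
They lie within $w(u'H)$ consecutive $L$-ranks.
If $w(Hv)\le t$, they lie within $t$ consecutive $R$-ranks.
Otherwise they all have $\rho=v$, so they are consecutive in $R$ and appear
there in the same order as in $L$.
In both cases they are covered by
\[
\lceil w(u'H)/t\rceil\le 2w(u'Hv)/\sqrt t=2Mw_k(u'Hv)/\sqrt t
\]
boxes.

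It remains to show $\sum w_k(u'Hv)\le W_k$, summing over the distinct chosen
triples $(u',H,v)$.
If $u'Hv$ occurs in $D_{j,p}$, it has an occurrence meeting the core.
By Lemma~\ref{lem:align}, this lies in a stage-$k$ edge occurrence whose hub
ends where $H$ ends.
Since $m$ is fixed, the edge occurrence determines $H$.
It determines $v$ by prefix-freeness, and then $u'$, because the shortest
solutions of~\eqref{eq:popular} for given $H$ and $v$ form a suffix-free set.
So at most $n_{k,j,p}$ triples occur in $D_{j,p}$, which
proves~\eqref{eq:claim}.

\emph{Returning to $g_k$.}
On each axis, cut the ranks of $g'$ into groups of $t$.
At most $4\boxes_t(g')$ pairs of groups share a point.
In the coordinates of $g_k$, the groups on one axis span disjoint intervals, of
which at most $N/t^2$ are longer than $t^2$.
These long groups hold at most $2N/t$ points in total.
So $4\boxes_t(g')+2N/t$ boxes of side $t^2$ cover the points of $g'$ within
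$g_k$.
Summing over the at most $2M$ values of $m$ gives
\[
\boxes_{t^2}(g_k)\le\#\{\mbox{irregular edges}\}+4\sum_mC(m,t)
+\Order\bigl((N+W_k)/t^{1/4}\bigr).
\]
By monotonicity, $Q(g_k)$ is at most twice the sum of the left side over $t$.
The first term sums to $\Order(Z_k+\sum_p\nu_{k,p}^2)$.
A charge of size $x$ is counted for at most $1+2x$ values of $t$, so the second
term sums to $\Order(C_k+\sum_p\nu_{k,p})$.
The third sums to $\Order(N+W_k)$, and $N\le Z_k$.
\qed
\end{proof}

\begin{lemma}\label{lem:charges}
$\Ex\sum_k(C_k+Z_k)=\Order(\kappa\log n)$.
\end{lemma}

\begin{proof}
Fix a pointer $p$ and write $S=S_p$.
We bound its expected contribution by $\Order(\log n)$.

\emph{Long runs.}
We first show, for every $s$:
\begin{itemize}
\item[$(*)$] In expectation, $\Order(1)$ edge occurrences formed in run steps
$k\le s$ contain $p$ and are longer than $\ell_s$.
\end{itemize}
The $\Order(1)$ steps with $\ell_k>\ell_s/(100c)$ are handled by~\eqref{eq:N}.
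In an earlier step, the block of such an occurrence is longer than $\ell_s/2$
and contains one of the positions $p\pm\lfloor\ell_s/4\rfloor$.
A block this long is not merged again during these steps, so there are at most
two of them.

\emph{Charges with $p$ in $\lambda$ or $\rho$.}
By symmetry, let $p$ lie in $\lambda$.
The charge is $\psi_k(S(p,e'])-\psi_k(S(p,e])$, where $e$ and $e'$ are the
right ends of $H$ and $\rho$.
Let $\xi_k$ be the right end of the first stage-$k$ vertex occurrence that
begins after $p$, or $\infty$ if there is none.
It is nondecreasing in $k$.
The hub begins after $p$ and the source of the edge does not, so
$\xi_{k-1}\le e<e'\le\xi_k$.
In a left step, the intervals $(e,e']$ of different occurrences are disjoint,
being translates of blocks by a common offset.
In any other step the intervals of the $\lambda$'s are disjoint for the same
reason, so only one contains $p$.
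The charges therefore telescope along a sequence in which both $k$ and the
string grow.
Their sum is at most $K+\log(2|\PP|)$.

\emph{Charges with $p$ in $H$.}
Let $U_s=[p-\ell_s,p+\ell_s]$ and $F(s)=\psi_s(S[U_s])$ for $0\le s\le K$.
Put $F(-1)=-\log(2|\PP|)$ and $F(K+1)=K$.
The function $F$ is nondecreasing and not random.
For a charge $\psi_k(X)-\psi_k(H)$, let $i$ be the largest $s\le k$ with $U_s$
inside $H$, or $-1$ if there is none.
Let $j$ be the smallest $s\ge k$ with $X$ inside $U_s$, or $K+1$ if there is
none.
The charge is at most
\[
F(j)-F(i)=\sum_{i\le s<j}\bigl(F(s+1)-F(s)\bigr).
\]
So it suffices to show, for each $s$, that the expected number of charges with
$i\le s<j$ is $\Order(1)$.

If $k\le s$, then $|X|>\ell_s$.
Outside run steps $|X|=\Order(\ell_k)$, so only $\Order(1)$ steps qualify
and~\eqref{eq:N} applies.
Run steps are covered by $(*)$.

If $k>s$, an end of $H$ is within distance $\ell_{s+1}$ of $p$.
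This end is $a-\alpha_{k-1}+1$ or $a+\beta_{k-1}$ for an anchor $a$ within
distance $\Order(\ell_k)$ of $p$, and $a$ determines the edge occurrence.
For $k\ge4$, the integer $a$ was already an anchor at stage $k-4$, and in
expectation there are $\Order(1)$ such candidates.
Since then, each radius has received an independent increment, uniform on
$\Omega(\ell_k)$ values.
The expected number of charges is thus $\Order(\ell_{s+1}/\ell_k)$, as it
trivially is for $k<4$.
These bounds sum to $\Order(1)$ over $k>s$.

\emph{Exponents.}
Outside run steps, $Z_k\le N_k$.
Assign each edge of $T$ formed in a run step to a pointer contained in one of
its occurrences.
Suppose it is assigned to $p$, and its block has length $d=(m+2)q\le n$.
Let $\mu$ of the $m+3$ old anchors of this block lie within distance
$(c+2)\ell_k$ of $p$.
Then $\mu\ge\min\{m+2,\ell_k/q\}$, so $m+2\le\mu(1+d/\ell_k)$ and
\[
\log(m+2)=\Order\bigl(\mu+|\{s\in[k,K]:\ell_s<d\}|\bigr).
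\]
An anchor belongs to at most two blocks, so by Lemma~\ref{lem:density} the
terms $\mu$ have expected sum $\Order(1)$ per step.
The other terms have expected sum $\Order(K)$ by $(*)$.
\qed
\end{proof}

\begin{proof}[of Theorem~\ref{th:static}]
By~\eqref{eq:N} and Lemmas~\ref{lem:perm}, \ref{lem:boxes}
and~\ref{lem:charges}, the skeleton has expected size $\Order(\kappa\log n)$
bits, that is, $\Order(\kappa)$ words.
By~\eqref{eq:N}, the tables have expected size $\Order(\Lambda(\kappa))$ words.
The top list has expected length $\Order(1)$ by Lemma~\ref{lem:density}.
Apply Markov's inequality and Lemma~\ref{lem:light}.
\qed
\end{proof}

\section{A data structure supporting updates}\label{sec:dynamic}

An \emph{edit tree} describes a string in terms of an earlier one.
It is a persistent AVL tree, as in~\cite{Ryt}, whose leaves are single letters
or nonempty intervals of the earlier string.
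Each node stores the length of its string.
An update is a constant number of splits and concatenations.
It takes $\tO(1)$ time, adds $\Order(\log n)$ nodes, and does not read the
earlier string.
The main task is to absorb an edit tree into the read-only structure.

\begin{theorem}\label{th:rebuild}
Let a read-only structure with budget $B$ for $T_0$ be given, with an edit tree
of $s$ nodes describing $T$ in terms of $T_0$.
With high probability, one can construct a read-only structure for $T$ with a
budget $B'=\Order(\Lambda(\kappa(T)))$, using $\tO(\hat B)$ time and
$\Order(\hat B)+\tO(1)$ words, where $\hat B=B+s+B'$.
\end{theorem}

Sections~\ref{sec:sweep} and~\ref{sec:build} prove this.
We try $B'=1,2,4,\dots$ and make $\Theta(\log n)$ independent \emph{trials} for
each value, stopping at the first success.
A trial draws a fresh parse and builds the skeleton step by step.
It is abandoned as soon as it violates the budget $B'$ or exceeds a time limit
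of $\tO(\hat B)$.
In particular, we may assume that every stage has $\tO(B')$ edges.

One fingerprint function is drawn for the whole rebuild.
We condition on its having no collision among equal-length substrings, of
length $\Order(n)$, of the padded $T$ and the padded strings $S_p$ of its
cover.
Colors are obtained by applying a fresh pairwise independent hash function to
fingerprints, so they are pairwise independent on all strings used in the
analysis.

\subsection{Sweeps and batches}\label{sec:sweep}

The construction uses two kinds of tables, too many to be stored together:
\begin{itemize}
\item[$\bullet$] the tables of all light stages of the old structure, with the
fingerprints of the blocks added;
\item[$\bullet$] a \emph{position table} for each finished light stage of the
new parse. It gives the two anchors of one occurrence in $T$ of every edge,
indexed both by out-rank and by in-rank.
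\end{itemize}
Only the position table of the latest finished light stage is kept.

\begin{lemma}\label{lem:sweep}
All these tables can be produced one after another in $\tO(\hat B)$ time and
$\Order(\hat B)+\tO(1)$ words.
\end{lemma}

\begin{proof}
Consecutive light stages are $\Order(\log\log n)$ steps apart.
So the table of one yields each entry of the next in $\tO(1)$ time, by
evaluation.
Starting from stage 0, this produces the tables of the first kind while holding
two at a time.
It also produces the ordinary table of any finished light stage of the new
parse.

Position tables are produced downwards.
Let $k'<k$ be consecutive light stages, and suppose we hold the position table
of stage $k$.
Regenerate the ordinary table of stage $k'$.
From the stored occurrence of each stage-$k$ edge, descend through the parts
$x$ and $y$ to stage $k'$, keeping track of positions.
This takes $\tO(1)$ time per edge.

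The descent reaches every stage-$k'$ edge of $T$.
The only blocks it skips are the inner ones among the $m+2$ merged in a run
step.
At the beginning of that round, the edges of all $m+2$ blocks lie inside the
hub, which has period $q$.
They are therefore equal, and the first is visited.
As $k'$ is the beginning of a round, nothing is lost.
\qed
\end{proof}

We call this process a \emph{sweep}.
A \emph{task} is a computation of $\tO(1)$ steps that may look up entries of
the tables, produce output, and spawn child tasks.
We schedule tasks depth first, following~\cite{BGM}.

\begin{lemma}\label{lem:batch}
A forest of $W$ tasks of depth $\tO(1)$, whose roots are supplied on demand,
can be run in $\tO(W+\hat B)$ time and $\Order(\hat B)+\tO(1)$ words.
\end{lemma}

\begin{proof}
Let $\theta=\lceil\hat B/\log^Cn\rceil$ for a large constant $C$.
Repeatedly take a \emph{batch} of the $\theta$ deepest pending tasks, or all of
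them if there are fewer; unread roots count as pending.
Run them in lockstep.
After each step make a sweep, and answer each lookup while its table is in
memory.
A batch costs $\tO(\hat B)$ time.
There are at most $W/\theta$ full batches, and every other batch increases the
minimum depth of a pending task.
A task runs only together with all deeper pending ones, so each positive depth
holds $\tO(\theta)$ pending tasks.
\qed
\end{proof}

\subsection{Constructing one stage}\label{sec:build}

Suppose the stages before $k$ are finished.
We construct stage $k$ using tasks.

\medskip\noindent\textbf{Comparisons.}
A task can evaluate any edge of the old structure.
By descending, it can find a letter or a prefix fingerprint of $T_0$.
At the start of the rebuild we use one task per leaf to compute the
fingerprints of all nodes of the edit tree.
From then on, a task can read letters and fingerprints of the padded $T$.
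By binary search, it can also find how far two positions of $T$ match to the
left or to the right.
These two match lengths reveal the first step at which two vertices differ.
So a task can compare vertices, and edges in any of the four lists, once the
relevant anchors are known.

\medskip\noindent\textbf{Finding anchors.}
A task can find the neighbors of a given anchor at any stage $j\le k$.
At stage 0 this is trivial.
At a finished light stage, it finds the right neighbor by binary search in the
out-list, comparing the text at the anchor with the occurrences in the position
table.
Exactly one edge matches, by prefix-freeness.
The in-list gives the left neighbor.

At any other stage it makes $\Order(1)$ calls for stage $j-1$.
Whether an anchor is dropped is decided from its neighbors, two colors or one
periodicity test.
The ends of a sequence of dropped anchors in a run step follow from how far the
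period $q$ extends, by Lemma~\ref{lem:local}(b).
The recursion has depth $\Order(\log\log n)$, so it takes $\tO(1)$ time.
Hence a task can also find the stage-$k$ block containing a given position: it
starts at stage 0 and, at each step, moves both ends past dropped anchors.

\medskip\noindent\textbf{Listing the edges.}
Two descents split any interval of $T_0$ into $\Order(\log n)$ old blocks and
powers of old blocks.
So the old edges and the nodes of the edit tree form a run-length grammar for
$T$ of depth $\Order(\log n)$.
It has $\Order(B\log n+s)$ symbols, because the skeleton spends at least one
bit per edge, and a task can compute any rule.

We traverse this grammar by tasks, keeping one ``visited'' bit per symbol.
On the first visit to a symbol, at a known position of $T$, the task outputs
the last position of the symbol and of each child, and spawns tasks for the
children.
For a power it also outputs the last position of the first copy, and spawns
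only that copy.
The output $\Gamma$ is an attractor of $T$, by the argument of~\cite{KP}.
Indeed, every letter is output.
A longer substring crosses a boundary between children of the lowest symbol
containing it.
It can be moved to the visited occurrence of that symbol and, inside a power,
shifted to the first boundary.
We add $1$ and $|T|$ to $\Gamma$.
This traversal has its own batches, so $\Gamma$ does not depend on the new
parse.
Its size is $\tO(\hat B)$, and it is streamed rather than stored.

Each $i\in\Gamma$ is a root of a second forest, which lists the stage-$k$
blocks meeting $[i-\beta_k,i+\alpha_k]\cap[1,|T|]$.
A task finds the block containing the midpoint of its interval, and spawns
tasks for what remains on either side.
These blocks belong to exactly the edge occurrences that contain $i$.
The resulting stream, a \emph{scan}, thus contains every stage-$k$ edge of $T$.
By Lemma~\ref{lem:density} its expected length is $\Order(|\Gamma|)$.
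With probability at least $0.9$, the scans of all stages have length
$\tO(\hat B)$, and then each takes $\tO(\hat B)$ time by Lemma~\ref{lem:batch}.

\medskip\noindent\textbf{Writing the skeleton.}
We sort by repeated passes, as in~\cite{MP}.
During one scan we keep the $\theta$ smallest distinct edges that exceed the
last edge already output.
Every $\theta$ arriving edges are merged into these by a sorting
network~\cite{Bat}, each layer of which is a batch of comparisons.
Thus $\tO(1)$ scans stream any of the lists of stage $k$ or $k-1$ in order.
Two such streams are joined by holding $\theta$ elements of one while replaying
the other, matching edges by length and fingerprint.

In this way we stream, for every edge, its ranks in all lists, its exponent and
anchors, and the ranks of its parts.
Every array of the skeleton, including each level in Lemma~\ref{lem:perm}, is
obtained from this stream by a constant number of sorts, duplicate removals and
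joins.
Each of these multiplies the time by $\tO(1)$ and needs $\Order(\theta)$ more
words.
The same stream gives the table of stage $k$, if it is to be stored, and the
position table, if the stage is light.

\begin{proof}[of Theorem~\ref{th:rebuild}]
A trial uses the stated space, and if it finishes, its output is a correct
structure with budget $B'$.
For $B'\ge c_2\Lambda(\kappa(T))$ it finishes with probability at least
$3/4-0.1>1/2$, by Theorem~\ref{th:static} and the bound on the scans.
So, with high probability, the search stops no later than at the first such
$B'$.
There are $\Order(\log^2n)$ trials in all.
\qed
\end{proof}

\subsection{Algorithm for updates}

The updates are divided into phases.
Let $T_j$ be the string at the beginning of phase $j\ge1$, and $T_0=T_1$.
During phase $j$ we hold:
\begin{itemize}
\item[$\bullet$] a read-only structure for $T_{j-1}$, with some budget $B$;
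\item[$\bullet$] a frozen edit tree describing $T_j$ in terms of $T_{j-1}$;
\item[$\bullet$] an active edit tree describing the current string in terms of
$T_j$.
\end{itemize}
The first structure, for a single letter, is built directly.
A phase lasts $\lceil B/\log^3n\rceil$ updates.
Each update changes the active tree and performs $\tO(1)$ steps of the rebuild
for $T_j$.
When the phase ends, the new structure replaces the old one, the frozen tree is
discarded, and the active tree is frozen.
An \texttt{access} passes through both trees and then uses
Section~\ref{sec:access}.
Accesses given together are run as tasks by Lemma~\ref{lem:batch}.

\begin{proof}[of Theorem~\ref{th:main}]
Each rebuild draws its random bits after its input is fixed.
Hence, even for adaptively chosen operations, all rebuilds meet the guarantees
of Theorem~\ref{th:rebuild} with high probability.
Assume that they do, and let $\kappa_j=\kappa(T_j)$.

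In phase $j$ we have $B=\Order(\Lambda(\kappa_{j-1}))=\Order(\kappa_{j-1}\log n)$.
So the phase has at most $1+\Order(\kappa_{j-1}/\log^2n)\le1+\kappa_{j-1}/100$
updates.
Suppose inductively that $\kappa_{j-1}\le2\kappa_j+20$.
By Theorem~\ref{th:stable}, $\kappa(T)$ stays within $4+0.06\kappa_j$ of
$\kappa_j$ throughout the phase.
This gives $\kappa_j\le2\kappa_{j+1}+20$ and completes the induction.
Thus $\kappa$ varies by only a constant factor over any constant number of
consecutive phases.

It follows that both trees have $\Order(\kappa(T)+\log n)$ nodes, and that the
old structure, the new one and the workspace take
$\Order(\Lambda(\kappa(T)))+\tO(1)$ words.
They form a constant number of memory regions, which we interleave.
Since $\kappa(T)\le\gamma(T)$, the space bound follows.

Conversely, the grammar of the read-only structure gives an attractor of size
$\Order(B\log n)$, so $\kappa(T)=\Order(B\log n)$.
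The rebuild therefore takes $\tO(B)$ time, and $\tO(1)$ steps per update finish
it within the phase.
The bounds for \texttt{access} follow from Section~\ref{sec:access} and
Lemma~\ref{lem:batch}.
\qed
\end{proof}

The proof gives Theorem~\ref{th:main} with $\kappa$ in place of $\gamma$.
No prefix has a larger $\kappa$ than the whole text, and an LZ77 phrase can be
appended by $\Order(\log n)$ updates.
This justifies the claim about loading made after Corollary~\ref{cor:main}.

\section{Concluding remarks}\label{sec:end}

A string can be edited in polylogarithmic time while occupying, up to an
additive polylogarithmic term, a constant number of words per position of its
smallest attractor.
The algorithm is Monte Carlo, and its polylogarithmic factors are large.
It would be interesting to make it deterministic, and to decide whether
$\gamma=\Order(\kappa)$ always holds.

We have not obtained $n^{o(1)}$ time for a single \texttt{access} in this
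space, and we prove no lower bound that excludes it.
Such a result would settle the open problems for $z$ and $r$ mentioned in the
introduction.
It would also solve the following problem.
Let the two letters of a Fibonacci word of length $\Theta(N)$ act as two
arbitrary permutations of $[N]$.
Store these in $\Order(N)$ words so that the product along any prefix can be
applied to any element in $N^{o(1)}$ time.
Fibonacci words have attractors of size two~\cite{MRRRS}, so the string that
lists all $N$ trajectories has $\gamma=\Order(N)$, and each such query is an
\texttt{access} to it.

\end{document}
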